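\documentclass[a4paper,11pt,leqno]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{fullpage}

\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\eR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\TT}{\mathcal{T}}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Spectral norm of matrices with independent entries\\ via spanning trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(X_{ij})_{i,j\le n}$ be independent symmetric random variables with $\|X_{ij}\|_{2p}\le\kappa\|X_{ij}\|_p$ for all $p\ge1$. Meller determined the expected operator norm of $(a_{ij}X_{ij})_{i,j\le n}$ up to a power of $\log\log n$. We give a short, elementary proof of his theorem by the trace method. The proof also removes the iterated logarithm, and so yields the two-sided estimate conjectured by Lata{\l}a and \'Swi\k{a}tkowski.

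\medskip
\noindent\textbf{\textit{AMS MSC 2010:}} 60B20, 46B09
\end{abstract}

\section{Introduction}

A basic question about an inhomogeneous random matrix is how its operator norm depends on the sizes and on the distributions of its entries. Given a real matrix $A=(a_{ij})_{i,j\le n}$ and independent random variables $(X_{ij})_{i,j\le n}$, we put $Z:=(a_{ij}X_{ij})_{i,j\le n}$ and ask for the order of
\[
\Ex\|Z\|_{op}=\Ex\sup_{v,w\in B_2}\sum_{ij}a_{ij}X_{ij}v_iw_j ,
\]
where $B_2$ is the Euclidean unit ball. The relation $f\lesssim g$ stands for $f\le Cg$ with a numerical constant $C$. In $f\lesssim^\kappa g$ the constant may depend on $\kappa$, and $f\approx^\kappa g$ means that this holds in both directions. We set $\Log x:=\ln(x\vee e)$, $\|X\|_p:=(\Ex|X|^p)^{1/p}$ and $A_I:=(a_{ij})_{i,j\in I}$, and use the last notation for other square matrices too. The answer involves three parameters:
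\begin{align*}
M(A)&:=\max_i\|(a_{ij})_j\|_2+\max_j\|(a_{ij})_i\|_2,\\
R_X(A,p)&:=\sup_{v,w\in B_2}\Big\|\sum_{ij}a_{ij}X_{ij}v_iw_j\Big\|_p,\\
D(A,X)&:=\max_{1\le k\le n}\ \min_{I\subset[n],\,|I|\le k}R_X(A_{[n]\setminus I},\Log k).
\end{align*}
Norms and parameters of an empty matrix are understood to be zero.

For standard Gaussian $X_{ij}$, Bandeira and van Handel \cite{BvH} proved that $\Ex\|Z\|_{op}\lesssim M(A)+\sqrt{\Log n}\max_{ij}|a_{ij}|$, and Lata{\l}a, van Handel and Youssef \cite{LvHY} found a two-sided estimate. For Rademacher variables (symmetric signs), Seginer \cite{Seg} obtained the bound $\Ex\|Z\|_{op}\lesssim(\Log n)^{1/4}M(A)$. In the same case Lata{\l}a and \'Swi\k{a}tkowski \cite{LS} showed that $M(A)+D(A,X)\lesssim\Ex\|Z\|_{op}$ and conjectured the opposite inequality. Lata{\l}a \cite{Lat} proved it for $a_{ij}\in\{0,1\}$, and for general $A$ up to a factor $\Log\Log\Log n$.

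Both examples belong to the class SRV$(\kappa)$, $\kappa\geq1$, of symmetric random variables such that
\begin{equation}\label{eq:reg}
\|X\|_{2p}\le\kappa\|X\|_p\qquad\text{for all }p\ge1 .
\end{equation}
The lower bound and the conjecture extend to this class \cite[Theorem 4.1 and Conjecture 4.3]{LS}. The main result of Meller \cite[Theorem 1.1]{Mel} is the theorem below with an additional factor $(\Log\Log n)^{C(\kappa)}$ in both upper bounds. We prove it without this factor.

\begin{theorem}\label{thm:main}
Let $(X_{ij})_{i,j\le n}$ be independent variables from the class SRV$(\kappa)$ with $\Ex|X_{ij}|=1$. Then every real matrix $A=(a_{ij})_{i,j\le n}$ satisfies
\begin{equation}\label{eq:mainR}
\Ex\|Z\|_{op}\lesssim^\kappa M(A)+R_X(A,\Log n)
\end{equation}
and
\begin{equation}\label{eq:mainD}
\Ex\|Z\|_{op}\approx^\kappa M(A)+D(A,X).
\end{equation}
\end{theorem}

Thus the conjecture holds in the class SRV$(\kappa)$, and in particular for Rademacher matrices \cite[Conjecture 1.2]{LS}. The upper bounds come from one moment inequality, of which \eqref{eq:mainR} is the case $p\approx\Log n$.

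\begin{theorem}\label{thm:mom}
In the setting of Theorem \ref{thm:main}, for every integer $p\ge1$,
\[
\big(\Ex\|Z\|_{op}^{2p}\big)^{1/(2p)}\le\kappa\,(2n)^{1/(2p)}\big(7M(A)+18R_X(A,2p)\big).
\]
\end{theorem}

The proof in \cite{Mel}, which builds on \cite{Lat}, first reduces the problem to sparse matrices by a theorem of \cite{LvHY}. It treats subgaussian entries by cutting unit vectors into level sets and connected pieces. General entries are then compared with products of subgaussian ones, and the number of factors is handled by induction. This relies on a decomposition theorem for suprema and on two-sided moment formulas. We need none of these steps.

Instead, we expand a trace into closed walks of length $2p$ and group the walks by a spanning tree. A contributing walk visits at most $p+1$ vertices, and one fixed submatrix of this size is bounded by $R_X(A,2p)$ with a net. The difficulty is to sum over all positions of the tree. For this we enlarge the entries on the tree: an edge from a vertex with $c$ children to one of them gains about $M(A)/\sqrt c$ in modulus. The norm of the submatrix grows by at most $7M(A)$. On the other hand, the weight of every walk with this tree grows so much that the reciprocals of the gains are summable over all trees.

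Summing the variances along a spanning tree of a walk is an idea from \cite{BvH}, developed further in \cite{LvHY}. In \cite{BvH} the remaining coefficients are replaced by their maximum. The new step here is the enlargement, which lets us keep them and reassemble the walks into a small matrix. The possibility of a trace proof for Rademacher matrices was raised in a remark in \cite{Lat}.

\medskip
\noindent\textbf{Organization of the paper.} Section \ref{sec:tools} collects elementary tools. Section \ref{sec:main} derives Theorem \ref{thm:main} from Theorem \ref{thm:mom}. The arguments for \eqref{eq:mainD} given there are versions of known ones, which \cite{Mel} quotes from \cite{LS}; we write them out so that no outside result is needed. Section \ref{sec:mom} contains the proof of Theorem \ref{thm:mom} and can be read directly after Lemma \ref{lem:trees}.

\section{Tools}\label{sec:tools}

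From now on the assumptions of Theorem \ref{thm:main} are in force, $A\ne0$ and $M:=M(A)$. Since $2m\le2^m$, iterating \eqref{eq:reg} gives
\begin{equation}\label{eq:growth}
\|X_{ij}\|_{2m}\le\kappa^m,\qquad m=1,2,\dots
\end{equation}
In particular, by orthogonality,
\begin{equation}\label{eq:R2}
R_X(A,2)\le\kappa\max_{ij}|a_{ij}|\le\kappa M .
\end{equation}
Small submatrices are handled by the usual net argument.

\begin{fact}\label{fa:net}
If $I,J\subset[n]$, $r\ge1$ and $|I|+|J|\le r$, then
\[
\big(\Ex\|(Z_{ij})_{i\in I,j\in J}\|_{op}^r\big)^{1/r}\le18R_X(A,r).
\]
\end{fact}

\begin{proof}
By comparison of volumes, the unit spheres of $\eR^I$ and $\eR^J$ have $1/4$-nets with at most $9^{|I|}$ and $9^{|J|}$ points. Replacing unit vectors $v,w$ by their nearest net points changes $\langle v,Bw\rangle$ by at most $\|B\|_{op}/2$. Hence $\|B\|_{op}\le2\max|\langle v,Bw\rangle|$ for every $I\times J$ matrix $B$, where the maximum is over the nets. Bounding the $r$-th power of the maximum by the sum of the $r$-th powers, we see that the expectation in question is at most $2^r9^rR_X(A,r)^r$.
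\end{proof}

Let $V$ be a finite set. For $o\in V$, let $\TT(o)$ be the family of all trees whose vertex set is a subset of $V$ containing $o$. We regard $o$ as the root. In a given tree $T$, we write $x\to y$ if $y$ is a child of $x$, and $c_T(x)$ is the number of children of $x$. The next lemma is proved by induction on the height, a device familiar from cluster expansions (see e.g.\ \cite{FP}).

\begin{lemma}\label{lem:trees}
Let $(q_{xy})_{x,y\in V}$ be nonnegative numbers with $\sum_yq_{xy}\le1/(4e)$ for every $x$. Put
\[
\omega(T):=\prod_{x\to y}c_T(x)\,q_{xy}.
\]
Then $\sum_{T\in\TT(o)}\omega(T)\le2$ for every $o\in V$.
\end{lemma}

\begin{proof}
Let $F_h(o)$ be the sum restricted to trees of height at most $h$, so that $F_0\equiv1$. Suppose that $F_h\le2$ on $V$. A tree of height at most $h+1$ is determined by the set $S$ of children of its root and by the subtrees, of height at most $h$, rooted at the points of $S$. Dropping the requirement that these subtrees be disjoint, and using $c^c\le e^cc!$ (with $0^0=1$), we get
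\[
F_{h+1}(o)\le\sum_{c\ge0}c^c\sum_{|S|=c}\ \prod_{y\in S}2q_{oy}
\le\sum_{c\ge0}\frac{c^c}{c!}\Big(2\sum_yq_{oy}\Big)^c\le\sum_{c\ge0}2^{-c}=2 .\qedhere
\]
\end{proof}

The last tool says that \eqref{eq:reg} passes to linear combinations. Estimates of this kind are known (cf.\ \cite{LSt}). We use it only for the lower bound in \eqref{eq:mainD}.

\begin{fact}\label{fa:sums}
Let $\beta:=\log_2(2\kappa^2)$. Every linear combination $S$ of the variables $X_{ij}$ satisfies
\[
\|S\|_r\le(4r/s)^\beta\|S\|_s\qquad\text{for }r\ge s\ge2 .
\]
\end{fact}

\begin{proof}
After rounding $s$ down and $r$ up to powers of $2$, it suffices to show that $\|S\|_{4q}\le2\kappa^2\|S\|_{2q}$ for integers $q\ge1$. Write $S=\sum_l\zeta_l$ with independent $\zeta_l$ from SRV$(\kappa)$. By symmetry,
\[
\Ex S^{2q}=(2q)!\sum_{|m|=q}\mu(m),\qquad\mu(m):=\prod_l\frac{\Ex\zeta_l^{2m_l}}{(2m_l)!},
\]
where $m$ runs over multi-indices. A multi-index with $|m|=2q$ has an even number of odd coordinates. So we can fix a splitting $m=m'+m''$ with $|m'|=|m''|=q$ and $|m'_l-m''_l|\le1$ for all $l$. If $m'_l>0$, then $m_l\le4m_l'$ and hence $\|\zeta_l\|_{2m_l}\le\kappa^2\|\zeta_l\|_{2m'_l}$. The same is true for $m''$, so $\mu(m)\le\kappa^{8q}\mu(m')\mu(m'')$. Since the pair $(m',m'')$ determines $m$,
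\[
\Ex S^{4q}\le\binom{4q}{2q}\kappa^{8q}(\Ex S^{2q})^2\le(2\kappa^2)^{4q}(\Ex S^{2q})^2 .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

In this section we take Theorem \ref{thm:mom} for granted.

\begin{proof}[Proof of \eqref{eq:mainR}]
Apply Theorem \ref{thm:mom} with $p=\max\{1,\lfloor\frac12\Log n\rfloor\}$. As $p\ge\frac14\Log n$, we have $(2n)^{1/(2p)}\le\sqrt2\,e^2$. Either $2p\le\Log n$, so that $R_X(A,2p)\le R_X(A,\Log n)$, or $p=1$ and \eqref{eq:R2} applies.
\end{proof}

To pass to $D(A,X)$ we use the block decomposition of \cite{LvHY}, as in \cite[Remark 4.5]{LS}. For the part far from the diagonal a variance computation is enough.

\begin{proof}[Proof of the upper bound in \eqref{eq:mainD}]
Let $D:=D(A,X)$ and $N_k:=2^{6^k}$ for $k\ge1$, so that $N_{k+1}=N_k^6$. Choose sets $J_k\subset[n]$ with
\begin{equation}\label{eq:Jk}
|J_k|\le N_k,\qquad R_X(A_{[n]\setminus J_k},\ln N_k)\le D,
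\end{equation}
taking $J_k=[n]$ when $N_k\ge n$. Put $I_0:=\emptyset$, $I_1:=J_1$ and, for $k\ge1$,
\[
I_{k+1}:=I_k\cup J_{k+1}\cup\big\{j:\ a_{ij}^2+a_{ji}^2>M^2N_k^{-4}\text{ for some }i\in I_k\big\}.
\]
Since $\sum_j(a_{ij}^2+a_{ji}^2)\le M^2$, each $i\in I_k$ contributes at most $N_k^4$ indices to the last set. As $2N_k(1+N_k^4)\le N_{k+1}$, induction gives $|I_k|\le2N_k$. Let $\ell(i):=\min\{k:i\in I_k\}$ and split
\[
Z=Z^{(-1)}+Z^{(0)}+Z^{(1)}+W+W'.
\]
Here $Z^{(d)}$ keeps the entries with $\ell(j)-\ell(i)=d$, $W$ those with $\ell(j)\ge\ell(i)+2$, and $W'$ those with $\ell(i)\ge\ell(j)+2$.

Each $Z^{(d)}$ consists of blocks that share no rows and no columns. Every block is a submatrix of $Z_{I_{k+2}\setminus I_k}$ for some $k\ge0$. Therefore
\[
\|Z^{(d)}\|_{op}\le\max_{k\ge0}\xi_k,\qquad\text{where }\xi_k:=\|Z_{I_{k+2}\setminus I_k}\|_{op}.
\]
Comparison with the Hilbert--Schmidt norm gives $\Ex\xi_0^2\le2N_2\kappa^2M^2$. For $k\ge1$ we apply Theorem \ref{thm:mom} to $A_{I_{k+2}\setminus I_k}$ with $p_k=6^{k-1}$. This is a submatrix of $A_{[n]\setminus J_k}$, and we have $2p_k\le\ln N_k$ and $(4N_{k+2})^{1/(2p_k)}\lesssim1$. So \eqref{eq:Jk} yields $\|\xi_k\|_{2p_k}\le K:=C\kappa(M+D)$ with a numerical constant $C$. Consequently,
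\[
\Ex\max_{k\ge1}\xi_k\le2K\Big(1+\sum_{k\ge1}\Ex\big(\xi_k/(2K)\big)^{2p_k}\Big)\le2K\Big(1+\sum_{k\ge1}4^{-p_k}\Big)\le4K .
\]

Now write $W=(\tilde a_{ij}X_{ij})$ and $G:=WW^\top$. If $\ell(i)=k$ and $\tilde a_{ij}\neq0$, then $j\notin I_{k+1}$, so $\tilde a_{ij}^2\le M^2N_k^{-4}$. The matrix $\Ex G$ is diagonal, with entries in $[0,\kappa^2M^2]$. By independence of the columns and \eqref{eq:growth},
\[
\Var(G_{ii'})\le\sum_j\Ex W_{ij}^2W_{i'j}^2\le\kappa^8\sum_j\tilde a_{ij}^2\tilde a_{i'j}^2\le\kappa^8M^4N_k^{-4},\qquad k=\max\{\ell(i),\ell(i')\}.
\]
At most $4N_k^2$ pairs $(i,i')$ correspond to a given $k$, and $\sum_k4N_k^{-2}\le1$. Thus
\[
\Ex\|W\|_{op}^2=\Ex\|G\|_{op}\le\|\Ex G\|_{op}+\Big(\sum_{i,i'}\Var(G_{ii'})\Big)^{1/2}\le2\kappa^4M^2 .
\]
The same argument applies to the transpose of $W'$. Adding the five bounds finishes the proof.
\end{proof}

The lower bound is due to Lata{\l}a and \'Swi\k{a}tkowski \cite[Theorem 4.1]{LS}. We follow the scheme of their proof of \cite[Theorem 1.1]{LS}.

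\begin{proof}[Proof of the lower bound in \eqref{eq:mainD}]
By Jensen's inequality, $\Ex\|Z\|_{op}\ge\Ex\|(|Z_{ij}|)_j\|_2\ge\|(a_{ij})_j\|_2$ for every $i$, and likewise for columns. So $M\le2\Ex\|Z\|_{op}$. Fix $k\le n$ and put
\[
r:=\Log k,\qquad\rho:=\min_{|I|\le k}R_X(A_{[n]\setminus I},r).
\]
We have to show that $\rho\lesssim^\kappa\Ex\|Z\|_{op}$, so we may assume that $\rho>2\kappa M$. By \eqref{eq:R2} and Fact \ref{fa:sums}, we may also assume that $k$ exceeds a large constant depending on $\kappa$.

Let $|I|\le k$. Take $v,w\in B_2$ vanishing on $I$ with $\|\sum_{ij}Z_{ij}v_iw_j\|_r\ge\rho$. Put $\delta:=(2r)^{-\beta}$ and $J:=\{i:|v_i|\vee|w_i|>\delta\}$. Then $J\cap I=\emptyset$ and, for large $k$, $|J|\le2\delta^{-2}\le\sqrt k$. By Fact \ref{fa:sums} with $s=2$,
\[
\Big\|\sum_{(i,j)\notin J\times J}Z_{ij}v_iw_j\Big\|_r\le(2r)^\beta\kappa\delta\Big(\sum_{ij}a_{ij}^2(v_i^2+w_j^2)\Big)^{1/2}\le\kappa M .
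\]
Hence $S:=\sum_{i,j\in J}Z_{ij}v_iw_j$ satisfies $\|S\|_r\ge\rho/2$ and $|S|\le\|Z\|_{op}$. We repeat this construction $\lfloor\sqrt k\rfloor$ times, each time taking for $I$ the union of the previous sets $J$. The resulting sums $S_l$ are independent.

Let $s:=r/(4\beta\ln8)$, so that $2\le s\le r$ for large $k$. Fact \ref{fa:sums} gives $\|S_l\|_s\gtrsim^\kappa\rho$ and $\|S_l\|_{2s}\le8^\beta\|S_l\|_s$. By the Paley--Zygmund inequality,
\[
\Pro\big(|S_l|\ge\tfrac12\|S_l\|_s\big)\ge(1-2^{-s})^2\,8^{-2\beta s}\ge\frac1{2\sqrt k}.
\]
One of these $\lfloor\sqrt k\rfloor$ independent events occurs with probability at least $1-e^{-1/4}$, and then $\|Z\|_{op}\gtrsim^\kappa\rho$.
\end{proof}

\section{Proof of Theorem \ref{thm:mom}}\label{sec:mom}

Let $V:=[2n]$ and
\[
H:=\begin{bmatrix}0&Z\\ Z^\top&0\end{bmatrix}.
\]
This matrix is symmetric and has zero diagonal. Its entries $H_f:=H_{xy}$, indexed by the edges $f=\{x,y\}$ of the complete graph on $V$, are independent and symmetric. So we may assume that $H_f=\eps_f|H_f|$, where the $\eps_f$ are independent Rademacher variables, independent of the moduli. Put
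\[
\sigma_{xy}:=\Ex|H_{xy}|,\qquad L:=2\sqrt e\,M,\qquad q_{xy}:=\sigma_{xy}^2/L^2 .
\]
Then $\sum_yq_{xy}\le1/(4e)$ for every $x$. Let $\omega(T)$ be the corresponding weights from Lemma \ref{lem:trees}. Since $\|Z\|_{op}^{2p}\le\tr(ZZ^\top)^p=\sum_{o\le n}(H^{2p})_{oo}$, it suffices to prove that for each $o\le n$
\begin{equation}\label{eq:goal}
\Ex(H^{2p})_{oo}\le2\kappa^{2p}\big(7M+18R_X(A,2p)\big)^{2p}.
\end{equation}

\medskip
\noindent\emph{Step 1: walks and their trees.} Let $\Gamma$ be the set of closed walks $\gamma$ of length $2p$ that start at $o$ and pass through each edge $f$ an even number of times, say $2m_f(\gamma)$. By independence and symmetry,
\begin{equation}\label{eq:walks}
\Ex(H^{2p})_{oo}=\sum_{\gamma\in\Gamma}\prod_f\Ex H_f^{2m_f(\gamma)} .
\end{equation}
We have $\sum_fm_f(\gamma)=p$, so the edges used by $\gamma$ form a connected graph with at most $p+1\le2p$ vertices. For each $\gamma\in\Gamma$ choose any spanning tree $T(\gamma)\in\TT(o)$ of this graph.

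\medskip
\noindent\emph{Step 2: enlarging the entries on a tree.} Fix $T\in\TT(o)$ whose vertex set $I$ has at most $2p$ elements. For an edge $f=\{x,y\}$ of $T$ with $x\to y$, put $b_f:=L/\sqrt{c_T(x)}$. For all other edges put $b_f:=0$. Let $Y$ be the symmetric $I\times I$ matrix with zero diagonal and entries
\[
Y_f:=\eps_f\big(|H_f|+b_f\big).
\]
Then $Y=H_I+U+U^\top$, where $U_{xy}=\eps_{\{x,y\}}b_{\{x,y\}}$ if $x\to y$, and $U_{xy}=0$ otherwise. Every vertex has at most one parent, so the rows of $U$ have disjoint supports. Every nonzero row has Euclidean length $L$. Hence $\|U\|_{op}\le L$. Moreover, $\|H_I\|_{op}$ is the norm of a submatrix of $Z$ with $|I|\le2p$ rows and columns in total. As $2L\le7M$, Fact \ref{fa:net} gives
\begin{equation}\label{eq:Y}
\Ex\|Y\|_{op}^{2p}\le\big(7M+18R_X(A,2p)\big)^{2p}.
\end{equation}

\medskip
\noindent\emph{Step 3: comparing the walks.} We have $|Y_f|\ge|H_f|$ and $|Y_f|\ge b_f$ for every edge $f\subset I$. If $f=\{x,y\}$ is an edge of $T$ with $x\to y$, and $m\ge1$, then $\|H_f\|_{2m}\le\kappa^m\sigma_{xy}$ by \eqref{eq:growth}, and therefore
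\[
\Ex H_f^{2m}\le\kappa^{2m}\sigma_{xy}^2\,\|H_f\|_{2m}^{2m-2}
\le\kappa^{2m}\frac{\sigma_{xy}^2}{b_f^2}\,\|Y_f\|_{2m}^{2m}
=\kappa^{2m}c_T(x)\,q_{xy}\,\Ex Y_f^{2m}.
\]
A walk with $T(\gamma)=T$ stays in $I$ and has $m_f(\gamma)\ge1$ for every edge $f$ of $T$. We use the last inequality on the edges of $T$, and $\Ex H_f^{2m}\le\Ex Y_f^{2m}$ on the other edges. Since $\sum_fm_f(\gamma)=p$, we obtain
\begin{align*}
\sum_{\gamma:\,T(\gamma)=T}\ \prod_f\Ex H_f^{2m_f(\gamma)}
&\le\kappa^{2p}\omega(T)\sum_{\gamma:\,T(\gamma)=T}\ \prod_{f\subset I}\Ex Y_f^{2m_f(\gamma)}\\
&\le\kappa^{2p}\omega(T)\,\Ex(Y^{2p})_{oo}\\
&\le\kappa^{2p}\omega(T)\big(7M+18R_X(A,2p)\big)^{2p}.
\end{align*}
For the second inequality, note that the $Y_f$ are independent and symmetric. Thus $\Ex(Y^{2p})_{oo}$ expands as in \eqref{eq:walks} into nonnegative terms, one for each $\gamma\in\Gamma$ that stays in $I$. The third inequality follows from $(Y^{2p})_{oo}\le\|Y\|_{op}^{2p}$ and \eqref{eq:Y}.

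Summing over $T$ and applying Lemma \ref{lem:trees} gives \eqref{eq:goal}. This proves Theorem \ref{thm:mom}. \qed

\begin{remark}
Theorem \ref{thm:mom} and both upper bounds of Theorem \ref{thm:main} use \eqref{eq:reg} only through \eqref{eq:growth}. They therefore hold for all independent symmetric variables with $\Ex|X_{ij}|=1$ and $\|X_{ij}\|_{2m}\le\kappa^m$ for $m=1,2,\dots$. This includes symmetrized lognormal variables, which belong to no class SRV$(\kappa)$.
\end{remark}

\end{document}
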